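\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=1.25in,vmargin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\MCG}{\Mod^{\pm}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}[1]{\medskip\paragraph{{\bf #1}}}

\title[A dichotomy for normal subgroups]{A dichotomy for normal subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for all normal subgroups of the mapping class group of a closed surface of genus at least three: either every automorphism of the subgroup is induced by a homeomorphism of the surface, or each of its sufficiently large finitely generated subgroups is a nontrivial free product. There is no hypothesis on supports, and the subgroup is not required to contain $\Z^2$. Free splitting is thus the only obstruction to Ivanov's metaconjecture for automorphisms of normal subgroups. As one application we obtain the statement about automorphisms in the half-genus conjecture of Brendle and Margalit.
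\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_g$ be a closed orientable surface of genus $g\geq 3$. We write $\Mod(S)$ for its mapping class group and $\MCG(S)$ for the extended mapping class group. If $N$ is a nontrivial normal subgroup of $\Mod(S)$, then its normalizer in $\MCG(S)$, which is either $\Mod(S)$ or $\MCG(S)$, acts faithfully on $N$ by conjugation. We call $N$ \emph{geometric} if all of its automorphisms arise in this way.

\p{Two kinds of normal subgroups.} Ivanov's metaconjecture \cite{ivanov15} predicts that a sufficiently rich object attached to $S$ has no symmetries besides the mapping classes. Brendle and Margalit \cite{bm} confirmed this for the normal subgroups that contain an element supported on less than a third of the genus. On the other hand, Dahmani, Guirardel, and Osin \cite{dgo} found free normal subgroups, and Clay, Mangahas, and Margalit \cite{cmm} found normal subgroups that are infinite free products of right-angled Artin groups. These are far from geometric.

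Brendle and Margalit proposed a classification of normal subgroups along these lines: each should be either geometric or virtually an infinitely generated right-angled Artin group \cite[Conjecture 1.6]{bm}. The difficulty lies with the subgroups whose elements all have large support. The known rigidity theorems reconstruct the surface from commuting elements, and such a subgroup may have no noncyclic abelian subgroup at all.

In this paper we prove a dichotomy that covers every normal subgroup. The feature of the exotic examples that turns out to matter is that they are free products.

\subsection{Results on normal subgroups}

\begin{theorem}\label{main}
Let $g\geq 3$ and let $N$ be a nontrivial normal subgroup of $\Mod(S_g)$. At least one of the following holds.
\begin{enumerate}
\item $N$ is geometric.
\item There is a finite subset $F$ of $N$ so that every finitely generated subgroup of $N$ containing $F$ is a nontrivial free product.
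\end{enumerate}
\end{theorem}

By the Kurosh theorem every nontrivial free product satisfies (2). The examples above show that this alternative is needed.

We say that a group is \emph{locally one-ended} if each finite subset lies in a finitely generated one-ended subgroup. Theorem~\ref{main} will follow from the next statement, which gives a purely algebraic meaning to the words ``sufficiently rich.''

\begin{theorem}\label{main:ended}
For $g\geq 3$, every locally one-ended normal subgroup of $\Mod(S_g)$ is geometric.
\end{theorem}

\p{A criterion.} The hypothesis can be checked on a single subgroup.

\begin{prop}\label{criterion}
Fix a finite generating set of $\Mod(S)$. A normal subgroup $N$ is locally one-ended if and only if it contains a finitely generated one-ended subgroup $H$ so that $H\cap sHs^{-1}$ is infinite for each generator $s$.
\end{prop}

\begin{proof}
For necessity, take $H$ to contain an element $x$ of infinite order and each $s^{-1}xs$. For sufficiency, let $F\subset N$ be finite, and let $H'$ be generated by the conjugates $hHh^{-1}$, where $h$ ranges over a ball in $\Mod(S)$ containing $F$. Suppose $\langle H',F\rangle$ acts on a tree with finite edge stabilizers. Each of these conjugates fixes a unique vertex, and the vertex is the same for $h$ and $hs$. So they all fix the same vertex, and $F$ fixes it too. By Stallings' theorem $\langle H',F\rangle$ is one-ended.
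\end{proof}

\p{Applications.} The case $H\cong\Z^2$ already contains the statement about automorphisms in \cite[Theorem 1.1]{bm}, and also in its conjectured sharpening \cite[Conjecture 1.5]{bm}.

\begin{cor}\label{cor:half}
Suppose that $N$ is normal in $\Mod(S_g)$ and has a nontrivial element supported in a subsurface of genus $k<g/2$ with connected boundary. Then $N$ is locally one-ended, and hence geometric.
\end{cor}

Indeed, let $H\cong\Z^2$ be generated by two conjugates of this element, one supported on the first $k$ handles and one on the last $k$. Each Lickorish generator commutes with one of the two, so Proposition~\ref{criterion} applies.

An argument of Chen, recorded in \cite{bm}, gives uniqueness.

\begin{cor}
Let $N$ and $N'$ be normal in $\Mod(S_g)$ and $\Mod(S_{g'})$, where $g,g'\geq3$, and suppose that $N$ is locally one-ended. Any isomorphism $N\to N'$ is induced by a homeomorphism $S_g\to S_{g'}$.
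\end{cor}

To see this, note that by Theorem~\ref{main:ended} the two mapping class groups, being perfect, are the commutator subgroups of $\Aut N$ and $\Aut N'$. So the isomorphism extends to them, and Ivanov's theorem \cite{ivanov} applies.

\p{What we do not prove.} The second alternative of Theorem~\ref{main} is local. We do not show that it forces $N$ itself to be a free product, or that it excludes the first alternative. It also says nothing about the free factors, so it does not give the right-angled Artin conclusion of \cite[Conjecture 1.6]{bm}. Finally, unlike \cite{bm}, we treat automorphisms only and not abstract commensurators.

\p{Prior results.} Ivanov \cite{ivanov} proved that $\Mod(S)$ is geometric. The Torelli group was treated by Farb and Ivanov \cite{fi} and the Johnson kernel by Brendle and Margalit \cite{kg}, before the general theorem of \cite{bm}; McLeay \cite{mcleay} extended the latter to punctured surfaces.

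We take dividing sets and the commutator trick from \cite{bm}. Limiting $\mathbb R$-trees and shortening are due to Bestvina, Paulin, Rips, and Sela. Our treatment of quasiflats follows Behrstock, Hagen, and Sisto \cite{bhs}, and their coning construction was iterated in a similar way in \cite{ghps}. The idea of playing connectivity at infinity against large subsurface projections comes from Rafi and Schleimer \cite{rs}.

\subsection{Plan of the paper} Section~\ref{sec:back} collects background. The proof then has four parts.

\p{Cyclic splittings.} In Section~\ref{sec:cyclic} we show that a locally one-ended normal subgroup $N$ is also locally free of cyclic splittings. Otherwise $\Mod(S)$ would act on a tree without a fixed point.

\p{A quasi-action.} In Section~\ref{sec:qi} we deduce that $\Aut N$ acts by uniform quasi-isometries on a coned-off Cayley graph of $\Mod(S)$. If $N$ is purely pseudo-Anosov then nothing is coned off, and quasi-isometric rigidity finishes the proof.

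\p{Dividing sets.} In Section~\ref{sec:div} we produce a set of multicurves that $\Aut N$ permutes. The starting point is to cut $S$ into two homeomorphic halves. If the halves support elements of $N$, we find the multicurves from centralizers. If they do not, we find them from quasiflats.

\p{Walls.} Section~\ref{sec:walls} is the core of the paper. If an automorphism takes an irreducible subgroup into a curve stabilizer, we obtain a closed set of ending laminations, a wall. Twisting about a wall creates a new wall on one side of it, and we iterate. The multicurves of Section~\ref{sec:div} keep these nested walls from shrinking to a point. So they accumulate, and two consecutive walls run parallel for a long time, which is impossible.

In Section~\ref{sec:finish} we conclude that $\Aut N$ acts on the complex of curves, up to bounded error, and we prove the main theorems.

\section{Background}\label{sec:back}

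Let $G=\Mod(S)$. A \emph{domain} is an essential connected subsurface of $S$ other than a pair of pants; annuli and $S$ itself are allowed. Two domains \emph{overlap} if the boundary of each cuts the other. Fix a pure normal subgroup $G_0$ of finite index in $G$ so that distinct domains in one $G_0$-orbit overlap \cite{ivanovbook,bbf}.

Until Section~\ref{sec:finish}, $N$ is a locally one-ended normal subgroup of $G$ contained in $G_0$, and $\Gamma=\Aut N$. We regard $G$ as a subgroup of $\Gamma$. The words \emph{uniform}, \emph{bounded}, and \emph{close} refer to constants that do not depend on the element of $\Gamma$ at hand.

\p{Pure subgroups.} Let $N_R$ denote the group of elements of $N$ supported in a subsurface $R$, and let $C(x)$ denote the centralizer of $x$ in $N$. We use the following facts.
\begin{enumerate}
\item[(P1)] $N$ is torsion free and its solvable subgroups are finitely generated abelian. Two elements commute if nontrivial powers of them do, and an element preserves a domain if a nontrivial power does \cite{ivanovbook}.
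\item[(P2)] A non-abelian subgroup of $N$ is non-abelian on some component $R$ of its support. For any such $R$ it has an element that is pseudo-Anosov on $R$, and its centralizer is supported in the complement of $R$ \cite[Lemma 6.2]{bm}.
\item[(P3)] Suppose that an element of $N$ has a Nielsen--Thurston component that is non-peripheral in a connected subsurface $R$, and that its other components are inside or outside $R$. Then $N_R$ contains two independent pseudo-Anosov maps of $R$ \cite[Lemma 6.3]{bm}.
\item[(P4)] Suppose a torsion-free group acts acylindrically on a hyperbolic graph. The elements that move two sufficiently distant points by at most $r$ commute, and the nontrivial ones are loxodromic. This applies to curve graphs \cite{bowditch}. In particular the points of $\C(S)$ moved at most $r$ by a nontrivial reducible $x\in N$ are close to any curve fixed by $x$.
\end{enumerate}

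A nontrivial $x\in N$ is \emph{isolated} if $C(x)$ is cyclic. A subgroup is \emph{thin} if it is trivial or generated by an isolated element. By (P1), subgroups of thin groups are thin, and so is the normalizer in $N$ of a nontrivial thin group. Automorphisms of $N$ preserve these notions.

\p{Coned-off graphs.} We identify $G$ with the orbit of a marking. Each domain $Y$ then has a projection $\pi_Y\colon G\to\C(Y)$ to its curve graph and a projection distance $d_Y$. Fix a representative of each $G$-orbit of domains and of multicurves. For a domain or multicurve $Y$, let $Q_Y$ be the set of $h\in G$ for which $h^{-1}Y$ is the representative. This is the usual product region.

A $G$-invariant family $\U$ of proper domains is \emph{closed} if it contains every domain that can be isotoped into one of its members, boundary annuli included. The domains not in $\U$ are the \emph{witnesses}. The \emph{rank} is the maximal number of pairwise disjoint witnesses. We obtain a graph $X_\U$ from a Cayley graph of $G$ by joining all pairs of points in each left coset of $\Mod(Y)$, for each representative $Y\in\U$. Thus if $Y\in\U$, every element of $\Mod(Y)$ moves each point of $Q_Y$ by at most one.

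The following facts are standard \cite{mm,behrstock,hhs2,hhs3,bhs}.
\begin{enumerate}
\item[(C1)] Distance in $X_\U$ is comparable to the sum of the large $d_Y$ over the witnesses $Y$. With the witnesses as its unbounded domains, $X_\U$ is an asymphoric hierarchically hyperbolic space. It is hyperbolic if the rank is one.
\item[(C2)] Any $p,q\in G$ are joined by a hierarchy path, which is a uniform unparametrized quasigeodesic in each $X_\U$ and each $\C(Y)$. It passes close to $Q_Y$ if $d_Y(p,q)$ is large, and stays close to $Q_Y$ if $p,q\in Q_Y$. So if $X_\U$ is hyperbolic, then its geodesics shadow geodesics of $\C(S)$, each $Q_Y$ is uniformly quasiconvex, and $d_Y(p,q)$ is bounded whenever a uniform quasigeodesic from $p$ to $q$ stays far from $Q_Y$.
\item[(C3)] If $U$ and $Y$ overlap and $d_U(p,\partial Y)$ is large, then $d_Y(p,\partial U)$ is bounded. If $U$ is nested in $Y$ and $d_U(p,q)$ is large, then geodesics from $\pi_Y(p)$ to $\pi_Y(q)$ pass close to $\partial U$.
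\item[(C4)] If $d_Y(p,q)$ is bounded for all witnesses of complexity greater than $k$, then boundedly many witnesses of complexity $k$ have projection above the threshold of (C1). In particular, if $p$ and $q$ are far apart in $X_\U$ then a single witness has large projection.
\end{enumerate}

We say that $\Gamma$ \emph{quasi-acts} on $X_\U$ if there are uniform quasi-isometries $f_\gamma$ of $X_\U$, for $\gamma\in\Gamma$, so that $f_\gamma f_{\gamma'}$ is close to $f_{\gamma\gamma'}$ and $f_h$ is close to left multiplication by $h$ for $h\in G$. It follows that
\begin{equation}\label{eq:equiv}
f_\gamma(xp)\ \text{ is close to }\ \gamma(x)f_\gamma(p)\qquad\text{for all }x\in N,\ p\in G.
\end{equation}
The quasi-action descends to a further coning as soon as the $f_\gamma$ take the newly coned cosets to uniformly bounded sets.

\section{Cyclic splittings}\label{sec:cyclic}

Let $H\leq N$. A minimal simplicial $H$-tree is \emph{admissible} if its edge stabilizers are cyclic and $H\cap C(x)$ is elliptic for each nontrivial non-isolated $x\in N$. Admissibility is preserved by $\Gamma$, and by passing to the minimal subtree $T|H'$ of a subgroup $H'$. Two trees are \emph{compatible} if they have a common refinement.

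\begin{prop}\label{prop:rigid}
Every finitely generated $H_0\leq N$ lies in a finitely generated one-ended $H\leq N$, not a surface group, so that $H_0$ is elliptic in every admissible $H$-tree.
\end{prop}

\begin{proof}
We may assume that $H_0$ is non-abelian and one-ended. The group $N$ is not a closed surface group. Indeed, $\Aut N$ contains $G$, hence $\Z/2\times\Z/(2g+2)$, while finite groups of automorphisms of a hyperbolic surface group are cyclic or dihedral. Ascending chains of closed surface groups stabilize. So $N$ is the union of a chain $H_0\leq H_1\leq H_2\leq\cdots$ of finitely generated one-ended groups, where $H_n$ is not a surface group for $n\geq1$.

We apply the JSJ theorem of Guirardel and Levitt \cite[Corollary 9.1]{gl} to $H_n$, over cyclic groups, relative to the groups $H_n\cap C(x)$, with commensurability as the equivalence relation. Its hypotheses hold because the commensurator of an infinite cyclic subgroup is its centralizer, which is cyclic or elliptic. We obtain an admissible $H_n$-tree $T_n$, the collapsed tree of cylinders, with these properties:
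\begin{itemize}
\item it is compatible with every admissible $H_n$-tree;
\item segments of length three have trivial stabilizer; and
\item each vertex group is either elliptic in all admissible $H_n$-trees or is a quadratically hanging free group.
\end{itemize}
Suppose the proposition fails. Since $H_0$ lies in no free group, it is not elliptic in any $T_n$.

\emph{Step 1: finiteness.} We claim that for each $m\geq 1$ a family of pairwise compatible admissible $H_m$-trees is finite up to subdivision. A finite subfamily has a common refinement with $T_m$ \cite[Appendix A]{gl}, so it suffices to bound the number of edge orbits in an admissible refinement of $T_m$ without redundant vertices.

Consider the subtree that blows up a vertex of $T_m$. It contains a fixed point of the vertex group, or else a minimal subtree dual to disjoint curves on the surface, of which there are boundedly many. Its other edges lie on the paths that lead to this core from the attaching points of the edges of $T_m$. Along such a path the stabilizers are increasing cyclic groups containing an edge group of $T_m$, and by (P1) there are finitely many such groups. A vertex on the path is redundant unless the stabilizer grows there or two orbits of paths merge there. The claim follows.

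\emph{Step 2: a limit tree.} For fixed $m$ the trees $T_n|H_m$ with $n\geq m$ are pairwise compatible. Their edge groups are nontrivial, so no edge is subdivided more than once. By Step 1 they take finitely many values. After passing to a subsequence they are eventually constant for each $m$, and their union is an $N$-tree $T$. Its translates $hT$, for $h\in G$, restrict to admissible trees on each $H_m$. These restrictions are pairwise compatible, since $T_n$ is compatible with $hT|H_n$.

\emph{Step 3: an invariant tree.} For $x\in N$ consider the stabilizers of all edges on the axes of $x$ in all of the trees $hT$. Let $\ell(x)$ be twice the number of $\langle x\rangle$-orbits of their commensurability classes. By definition $\ell$ is $G$-invariant.

By Step 1 the trees $hT|H_m$ have a common refinement. In it, the edges whose stabilizers lie in a given commensurability class form a subtree, called a cylinder. No axis lies in a single cylinder, because centralizers of edge groups are elliptic. So $\ell|H_m$ is the length function of the tree of cylinders, and hyperbolic elements stay hyperbolic there. Thus $\ell$ is the length function of a minimal irreducible $N$-tree. Such a tree is determined by its length function, up to a unique equivariant isometry \cite{cm}, and so the action extends to $G$. But every action of $G$ on an $\mathbb R$-tree has a fixed point \cite{cv}. This is a contradiction.
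\end{proof}

\section{The quasi-action}\label{sec:qi}

For a domain $Y$ let $K_Y$ be the centralizer of $\Mod(Y)$ in $N$. Let $\U_0$ be the family of domains for which $K_Y$ is not thin. It is closed, and we write $X_0=X_{\U_0}$. The goal of this section is the following.

\begin{prop}\label{prop:qi}
The group $\Gamma$ quasi-acts on $X_0$.
\end{prop}

An \emph{$r$-center} of a subset of $N$ is a point of $X_0$ that each of its elements moves by at most $r$. We show that centers are coarsely unique, and then that they exist.

\begin{lemma}\label{lem:unique}
For each $r$ there is an $R$ so that, whenever $\langle x,y\rangle\leq N$ is not thin, the set of $r$-centers of $\{x,y\}$ has diameter at most $R$.
\end{lemma}

\begin{proof}
Suppose that $p_n,q_n$ are $r$-centers of $\{x_n,y_n\}$ whose distance tends to infinity. By (C4), after passing to a subsequence there are witnesses $U_n$ with $d_{U_n}(p_n,q_n)\to\infty$. Choose them of maximal complexity. For each fixed $j$ the domains $x_n^jU_n$ have the same property. By (C4) and (P1) we get $x_nU_n=U_n$ for large $n$, and likewise for $y_n$.

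If $K_{U_n}\neq1$, then $x_n$ and $y_n$ normalize this thin group, and so they generate a thin group. Suppose $K_{U_n}=1$. If $U_n$ is an annulus then $x_n=y_n=1$. If not, $\Stab_N(U_n)$ acts faithfully on $\C(U_n)$. By (P4) the elements $x_n$ and $y_n$ commute, and each is trivial or pseudo-Anosov on $U_n$. The centralizer of an element that is pseudo-Anosov on $U_n$ preserves $U_n$, and so is cyclic. In every case $\langle x_n,y_n\rangle$ is thin for large $n$.
\end{proof}

In particular a non-isolated element has bounded orbits in $X_0$.

\p{Quasi-trees.} For each of the finitely many $G_0$-orbits $\Y$ of witnesses, let $\C(\Y)$ be the quasi-tree of curve graphs of Bestvina, Bromberg, and Fujiwara \cite{bbf}. It is hyperbolic and comes with a coarsely surjective $N$-equivariant map from $G$. Distance in $\C(\Y)$ is comparable to the sum of the large $d_Y$ with $Y\in\Y$, so $X_0$ quasi-isometrically embeds in the product of the $\C(\Y)$. The maps $G\to\C(\Y)$ coarsely preserve the coarse median $\mu$ of $G$ \cite{hp}.

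If $K_Y=1$ for $Y\in\Y$, then $N$ acts acylindrically on $\C(\Y)$. This follows from the criterion of \cite[Section 6]{bbfs}, whose two hypotheses we check. The groups $\Stab_N(Y)$ act uniformly acylindrically on $\C(Y)$. And an element preserving three domains, the outer two of which have distant projections to the middle one $Y$, lies in $K_Y$ and so is trivial.

\begin{lemma}\label{lem:exist}
For each finite $F\subset N$ there is an $r$ so that $\gamma(F)$ has an $r$-center for every $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
List the orbits $\Y$ in order of non-increasing complexity. We prove by induction that, for every finite $F$, some point of $G$ has bounded $\gamma(F)$-displacement in the first $k$ quasi-trees. Let $\Y$ be the $k$th orbit.

Enlarge $F$ so that it contains pairwise non-commuting elements $a_1,a_2,a_3$ and generates a one-ended group $H_0$. Let $H$ be given by Proposition~\ref{prop:rigid}. By induction there is a $p\in G$ at which the $\gamma$-images of the generators of $H$ have bounded displacement in the first $k-1$ quasi-trees. Set
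\[
q=\mu(q_1,q_2,q_3),\qquad\text{where}\quad q_j=\mu\bigl(p,\gamma(a_j)p,\gamma(a_j^2)p\bigr).
\]
Then $q$ is close to $p$ in the first $k-1$ quasi-trees. It remains to bound the displacement of $\gamma(F)$ at $q$ in $\C(\Y)$.

\medskip\noindent\emph{Case 1: $K_Y=1$ for $Y\in\Y$.} Consider the automorphisms $\alpha$ of $H$ that restrict to a conjugation on $H_0$ and on each $H\cap C(x)$ with $x$ nontrivial and non-isolated. For each $\gamma$, choose $\alpha$ so that the generators of $H$ have the least possible displacement on $\C(\Y)$ under $\gamma\alpha$. We claim that these displacements are bounded.

If not, we apply the Rips--Sela argument \cite{ripssela}, in the form for acylindrical actions given by Groves and Hull \cite[Sections 4 and 5]{gh}. A rescaled subsequence converges to a nontrivial action of $H$ on an $\mathbb R$-tree with trivial tripod stabilizers and abelian arc stabilizers. Since $H$ is one-ended, this action is a graph of actions of simplicial, surface, and axial type. Far out in the sequence, the displacement can be decreased by a product of Dehn twists in the simplicial edges and automorphisms of the surface and axial pieces.

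By (P4), a nontrivial element that fixes an arc or is hyperbolic in the limit is eventually loxodromic on $\C(\Y)$, and hence is isolated. So arc stabilizers are cyclic, there are no axial pieces, and each $H\cap C(x)$ as above fixes a point. The shortening automorphisms therefore come from admissible splittings of $H$. The group $H_0$ is elliptic in these splittings, and being one-ended it lies in no surface piece. So the shortening automorphisms are among those allowed. This contradicts the choice of $\alpha$ and proves the claim.

It follows that $\gamma(F)$ has bounded displacement at some $o\in\C(\Y)$. If two of the points $p$, $\gamma(a_j)p$, $\gamma(a_j^2)p$ have large Gromov product at $o$, then $\gamma(a_j)$ or $\gamma(a_j^2)$ nearly fixes a long initial segment of $[o,p]$. By (P1) and (P4) this happens for at most one $j$. So two of the $q_j$ are close to $o$, and so is $q$.

\medskip\noindent\emph{Case 2: $K_Y\neq1$ for $Y\in\Y$.} Now $\Stab_N(Y)$ is thin. Suppose that the displacement tends to infinity for a sequence $\gamma_n$, with associated points $p^n$ and $q^n$. Fix a nonprincipal ultrafilter. A sequence $Y=(Y_n)$ in $\Y$ defines a partition of $H$: we put $x$ and $y$ in the same class when
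\[
d_{Y_n}\bigl(\gamma_n(x)p^n,\gamma_n(y)p^n\bigr)
\]
is bounded along the ultrafilter. By (C3), for two distinct sequences some class of the first and some class of the second cover $H$. By (C4), two elements of $H$ are separated by finitely many sequences. So the classes are the half-spaces of a simplicial $H$-tree $T$, with an equivariant map $H\to T$ \cite{dunwoody}. An edge stabilizer permutes a finite set of sequences, so it fixes one and is thin.

If $x$ is hyperbolic in $T$, choose $Y$ crossing its axis. For most $n$ the translates of $Y_n$ by $\gamma_n(x)^{\pm1}$ have distant projections to $Y_n$. So $\gamma_n(x)$ is loxodromic on $\C(\Y)$ \cite[Section 2]{bbfs}, and $x$ is isolated. Thus each nontrivial non-isolated element fixes exactly one vertex, and the minimal subtree of $T$ is admissible.

Hence $H_0$ fixes a vertex $u$. As $H_0$ is not thin, it fixes no sequence $Y$ with a nontrivial partition. So each $Y$ has a unique class $\kappa(Y)$ on the side of $u$. Edge stabilizers are cyclic, so for two of the three indices $j$ no two of $1,a_j,a_j^2$ lie in the same direction at $u$. For these $j$ at least two of the three elements lie in $\kappa(Y)$. Therefore $\pi_{Y_n}(q^n)$ stays at bounded distance from the projections of the orbit points in $\kappa(Y)$. Since $\kappa$ is $H_0$-equivariant, the same is true of $\gamma_n(x)q^n$ for $x\in F$. So every $d_{Y_n}(q^n,\gamma_n(x)q^n)$ is bounded along the ultrafilter. By (C4) this contradicts our assumption.
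\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:qi}]
Fix a non-commuting pair $F\subset N$, and let $r$ be given by Lemma~\ref{lem:exist}. For $\gamma\in\Gamma$ and $h\in G$, let $f_\gamma(h)$ be an $r$-center of $\gamma(hFh^{-1})$. Combining the two lemmas, for each finite $F'\subset N$ the point $f_\gamma(h)$ is an $r'$-center of $\gamma(hF'h^{-1})$, where $r'$ depends only on $F'$.

Take $F'=sFs^{-1}$ for a generator $s$ of $G$. By Lemma~\ref{lem:unique} the points $f_\gamma(h)$ and $f_\gamma(hs)$ are close. Next let $Y\in\U_0$ be a representative and take $F'$ to be a pair in $K_Y$ that generates a non-thin group. For $z\in\Mod(Y)$ both $f_\gamma(h)$ and $f_\gamma(hz)$ are $r'$-centers of $\gamma(hF'h^{-1})$, so they are close. Thus the $f_\gamma$ are uniformly coarsely Lipschitz on $X_0$.

Lemma~\ref{lem:unique} also gives \eqref{eq:equiv}, and shows that $f_h$ is close to left multiplication for $h\in G$. By \eqref{eq:equiv} and the Lipschitz property, $f_\gamma f_{\gamma'}(h)$ is a uniform center of $\gamma\gamma'(hFh^{-1})$, so it is close to $f_{\gamma\gamma'}(h)$. In particular $f_{\gamma^{-1}}$ is a coarse inverse of $f_\gamma$.
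\end{proof}

\section{Dividing sets}\label{sec:div}

In this section and the next we assume that $N$ has a nontrivial reducible element. By (P3), $N_R$ is then non-abelian for some proper connected subsurface $R$. Some nonseparating curve misses $R$, so all nonseparating annuli lie in $\U_0$.

Following \cite{bm}, a \emph{dividing set} is a multicurve that cuts $S$ into two connected \emph{sides}, with every curve bounding both. For a domain $Z$ let $X_Z$ denote $\Mod(Z)$ with the metric induced from $X_\U$.

\begin{prop}\label{prop:div}
There are closed families $\U_0\subseteq\U\subseteq\widehat\U$ so that $\Gamma$ quasi-acts, by the same maps, on $X=X_\U$ and on $\widehat X=X_{\widehat\U}$, and $\widehat X$ is hyperbolic. There is also a nonempty set $V$ of dividing sets so that the action of $G$ on $V$ and its sides extends to $\Gamma$, and $f_\gamma(Q_v)$ is uniformly Hausdorff close to $Q_{\gamma v}$ in $X$. Moreover one of the following holds.
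\begin{enumerate}
\item[(S)] For each side $Z$, the group $N_Z$ is non-abelian, $Z\in\U$, and $\gamma(N_Z)=N_{\gamma Z}$.
\item[(W)] Each side $Z$ of each $v\in V$ is a witness of $X$, and every witness in $Z$ has all of $v$ in its boundary. Up to bounded error, $f_\gamma$ is a product map on $Q_v\approx X_{Z_1}\times X_{Z_2}$, where $Z_1,Z_2$ are the sides of $v$.
\end{enumerate}
\end{prop}

\p{Lowering the rank.} Suppose that $\Gamma$ quasi-acts on a graph $X_\U$ of rank $\nu\geq2$. Form $\U'$ by adding all domains that lie in a member of a family of $\nu$ disjoint witnesses. The rank of $\U'$ is smaller. Behrstock, Hagen, and Sisto proved that uniform quasiflats of dimension $\nu$ in $X_\U$ have uniformly bounded image in $X_{\U'}$ \cite[Theorem 6.2]{bhs}. Any two points of a newly coned coset are close to such a quasiflat, namely a product of lines in the $\nu$ witnesses. So $\Gamma$ quasi-acts on $X_{\U'}$. Repeating this leads to a hyperbolic graph.

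\p{Halves.} A multicurve of $g+1$ curves $c_0,\dots,c_g$ can cut $S$ into two planar sides that are exchanged by an element of $G$. We call these sides \emph{halves}.

\begin{lemma}\label{lem:half}
If $Z$ is a half, then $N_Z$ is trivial or non-abelian.
\end{lemma}

\begin{proof}
Let $x\in N_Z$ be nontrivial. If $x$ has a component that is non-peripheral in $Z$, apply (P3). Otherwise $x$ is a multitwist about the $c_i$, say with nonzero exponent at $c_0$. Take a pair of pants in $Z$ with $c_0$ and $c_1$ in its boundary, and one in the other half with $c_0$ and $c_2$ in its boundary. Gluing them along $c_0$ gives a four-holed sphere $R$ with connected complement. By (P3) the group $N_R$ is non-abelian, and a translate of $R$ lies in $Z$.
\end{proof}

The two alternatives of the lemma give the two cases of the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:div} when $N_Z$ is non-abelian]
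Lower the rank until it is one, and let $X=\widehat X$ be the result. Let $V$ be the set of dividing sets with $N_{Z_1}$ and $N_{Z_2}$ both non-abelian. These sides lie in $\U_0$. By (P2), $N_{Z_2}$ is the centralizer in $N$ of $N_{Z_1}$, and indeed of any non-abelian normal subgroup of $N_{Z_1}$; the same holds with the sides exchanged.

Let $P_i=\gamma(N_{Z_i})$, and let $R_i$ be a component of the support of $P_i$ on which $P_i$ is non-abelian. By (P2) the $R_i$ are disjoint, and $N_{R_1}$ centralizes $P_2$. So $N_{R_1}$ is a normal subgroup of $P_1$, and it is non-abelian by (P3). Hence its centralizer is $P_2$. Likewise the centralizer of $N_{R_2}$ is $P_1$.

Let $Z_2'$ be the component of the complement of $R_1$ that contains $R_2$, and let $Z_1'$ be the complement of $Z_2'$. These are the sides of an element of $V$. The group $N_{Z_1'}$ centralizes $N_{R_2}$, so it lies in $P_1$. Similarly $N_{Z_2'}\leq P_2$. Taking centralizers gives the reverse inclusions, so $P_i=N_{Z_i'}$. This defines the action on $V$.

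The points of $Q_v$ are uniform centers of any non-commuting pair in $N_{Z_1}$. So \eqref{eq:equiv} and Lemma~\ref{lem:unique} show that $f_\gamma(Q_v)$ is close to $Q_{\gamma v}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div} when $N_Z$ is trivial]
Now the halves are witnesses of $X_0$. They remain witnesses when we lower the rank from some $\nu\geq3$. For if a half lay in a member of a family of $\nu$ disjoint witnesses, then the other half would contain $\nu-1$ of them, and by symmetry there would be $2(\nu-1)>\nu$ disjoint witnesses. So we reach a graph $X$ of rank two in which the halves are witnesses. No annulus is a witness of $X$: it would be separating, and its two sides would be witnesses as well.

Let $V'$ be the set of dividing sets both of whose sides are witnesses. For $v\in V'$ the region $Q_v$ is quasi-isometric to $X_{Z_1}\times X_{Z_2}$, and the factors are hyperbolic. A point of $\partial\C(U)$, with $U$ a witness, determines a standard ray up to finite distance. Two rays with disjoint domains span a standard orthant. We use two results from \cite[Section 4]{bhs}.
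\begin{itemize}
\item A two-dimensional quasiflat is at finite Hausdorff distance from a finite union of standard orthants. It lies in a neighborhood of the hull of any such union, of radius depending only on its quasi-isometry constants.
\item Two standard orthants coarsely coincide, or else their coarse intersection is a common boundary ray or a bounded set.
\end{itemize}

\emph{Step 1: the action on $V'$.} A standard orthant $O$ is the coarse intersection of two products of lines. So $f_\gamma(O)$ is at finite distance from a finite union of standard orthants and rays, which must include an orthant $O'$. In the same way $f_{\gamma^{-1}}(O')$ coarsely contains a standard orthant, and this can only be $O$. So $f_\gamma(O)$ is at finite distance from $O'$. Each boundary ray of an orthant is the coarse intersection of two orthants. Thus $\Gamma$ acts on the graph whose vertices are these rays and whose edges are the orthants.

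Given a complete bipartite subgraph, the domains of its two parts fill disjoint subsurfaces. These are connected because the rank is two, so they lie in the two sides of an element of $V'$. Hence the maximal complete bipartite subgraphs correspond to the elements of $V'$. So $\Gamma$ acts on $V'$ and on its sides, and it preserves inclusion of sides.

\emph{Step 2: uniformity.} Let $\alpha$ and $\beta$ be lines in $X_{Z_1}$ and $X_{Z_2}$ whose ends are standard rays. Let $\alpha'$ and $\beta'$ be lines in the factors of $Q_{\gamma v}$ joining the images of these rays. Then $f_\gamma(\alpha\times\beta)$ is at finite distance from $\alpha'\times\beta'$, which is coarsely its own hull. So it lies in a uniform neighborhood of $\alpha'\times\beta'$. Every point of $X_{Z_2}$ is close to the center of an ideal triangle formed by three such lines $\beta$. So the second coordinate of $f_\gamma(a,b)$ is close to the center of the image triangle, which depends only on $b$. The first coordinate is similar. Using also $\gamma^{-1}$, we find that $f_\gamma$ is uniformly close to a product of quasi-isometries from $Q_v$ onto $Q_{\gamma v}$.

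\emph{Step 3: minimal sides.} Suppose that the halves are not minimal among the sides of $V'$. Add to $\U$ all domains that lie in a minimal side. By Steps 1 and 2 the quasi-action descends. The halves are still witnesses and the rank is still two, so Steps 1 and 2 apply again. After finitely many repetitions the halves are minimal. Let $X$ be the resulting graph, and let $V$ consist of the elements of $V'$ with both sides minimal.

Let $v\in V$ and let $U\subseteq Z_1$ be a witness. The component of the complement of $U$ that contains $Z_2$ is a side of an element of $V'$, whose other side lies in $Z_1$. By minimality this component is $Z_2$, and so $v\subseteq\partial U$. Finally, lowering the rank once more gives $\widehat X$.
\end{proof}

\section{Walls}\label{sec:walls}

We keep the notation of Proposition~\ref{prop:div} and write $\hat d$ for distance in $\widehat X$. In this section we prove the following.

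\begin{theorem}\label{thm:reducible}
For each $\gamma\in\Gamma$ and each nonseparating curve $c$, the group $\gamma^{-1}(\Stab_N(c))$ is reducible.
\end{theorem}

The Gromov boundary of $\C(S)$ is the space $\EL$ of ending laminations \cite{klarreich}. Gabai proved that any two of its points lie on an embedded circle \cite{gabai}. In particular $\EL$ is path connected, and remains so when a point is removed. We say that points of $G$ converge to $\lambda\in\EL$ if their projections to $\C(S)$ do.

Fix $v\in V$, a base point $o\in Q_v$, and a nonprincipal ultrafilter. Statements about sequences are understood along the ultrafilter, and constants may now depend on $v$.

\p{Walls and sectors.} A \emph{wall} is a sequence $w=(\gamma_n,Y_n)$ with $\gamma_n\in\Gamma$ and $Y_n\in\U$, so that $\gamma_nv$ cuts $Y_n$ and the distance in $X$ from $f_{\gamma_n}(o)$ to $Q_{Y_n}$ is bounded in $n$. For $p\in G$ let
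\[
\delta_w(p)=\lim_n\hat d\bigl(f_{\gamma_n}(p),Q_{Y_n}\bigr)<\infty.
\]
By (C2) there is an $R_1$, the same for all walls, with the following property.
\begin{enumerate}
\item[($*$)] If $\delta_w\leq R$ at the ends of a geodesic of $\widehat X$, then $\delta_w\leq R_1$ on the geodesic, except within a distance of the ends that depends only on $R$.
\end{enumerate}
Let $\Lambda_w\subseteq\EL$ be the limit set of $\{\delta_w\leq R_1\}$. It is closed. Applying ($*$) to geodesics from $o$, we see that it contains the limit of any convergent sequence on which $\delta_w$ is bounded. So $\delta_w(p)\to\infty$ as $p\to\lambda\notin\Lambda_w$.

A \emph{sector} is a class of sequences of points of $\C(Y_n)$, where sequences at bounded distance are identified. The sector of $p\in G$ is the class of $\pi_{Y_n}f_{\gamma_n}(p)$, and the sector of $v$ is the class of $\pi_{Y_n}(\gamma_nv)$. If $p$ and $p'$ are near a point $\lambda\notin\Lambda_w$, then so is a geodesic of $\widehat X$ between them, and $\delta_w$ is large along it. By (C2) they have the same sector. So each point of $\EL\setminus\Lambda_w$ has a sector, and the sector is locally constant. Let $\Omega_w\subseteq\EL\setminus\Lambda_w$ be the set of points in the sector of $v$.

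\p{Twisting about a wall.} The next lemma produces a new wall that separates $v$ from a given one and does not run parallel to it.

\begin{lemma}\label{lem:child}
For each wall $w$ there is a wall $w'$ so that
\begin{enumerate}
\item $\Omega_{w'}$ is disjoint from $\Lambda_w$, and
\item for each $R$, the set on which $\delta_w$ and $\delta_{w'}$ are both at most $R$ has diameter in $\C(S)$ bounded in terms of $R$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_n\in\Mod(Y_n)$ be pseudo-Anosov on $Y_n$, or the Dehn twist if $Y_n$ is an annulus. The multicurves $\tau_n^k\gamma_nv$, for $k\in\Z$, are distinct. Since $\Gamma$ acts on $V$, so are the multicurves $\gamma_n^{-1}\tau_n^k\gamma_nv$. Only finitely many multicurves have all of their projections within $n$ of those of $o$. So we can choose $k_n$ and a domain $Y_n'$, cut by $\theta_nv$, with
\[
\theta_n=\gamma_n^{-1}\tau_n^{k_n}\gamma_n\qquad\text{and}\qquad d_{Y_n'}(o,\theta_nv)\geq n.
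\]

Since $Y_n\in\U$, all powers of $\tau_n$ move each point of $Q_{Y_n}$ by at most one. Hence, in both $X$ and $\widehat X$:
\begin{enumerate}
\item[($**$)] the distance from $p$ to $f_{\theta_n}(p)$ is bounded in terms of the distance from $f_{\gamma_n}(p)$ to $Q_{Y_n}$.
\end{enumerate}
In particular $f_{\theta_n}(o)$, and so some point $q_n\in Q_{\theta_nv}$, stays at bounded distance from $o$ in $X$. As $d_{Y'_n}(o,q_n)\to\infty$, the domain $Y_n'$ is not a witness of $X$. By (C2) the region $Q_{Y_n'}$ stays at bounded distance from $o$ in $X$. So $w'=(\theta_n,Y_n')$ is a wall.

For (1), let $\lambda\in\Lambda_w\setminus\Lambda_{w'}$. Choose $p$ very near $\lambda$ with $\delta_w(p)\leq R_1$. By ($**$) the point $f_{\theta_n}(p)$ is close to $p$ in $\widehat X$, while it is far from $Q_{Y_n'}$. So $d_{Y_n'}(p,f_{\theta_n}(p))$ is bounded, by (C2). Also $d_{Y_n'}(o,p)$ is bounded in $n$, because $p$ is a fixed element of $G$. Thus the $w'$-sector of $\lambda$ is the class of $\pi_{Y_n'}(o)$, and this is not the sector of $v$.

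For (2), suppose $\delta_w(p)$ and $\delta_{w'}(p)$ are at most $R$. Then $p$ is close to $f_{\theta_n}(p)$, which is close to $Q_{Y_n'}$. So in $\C(S)$ any two such points are close to $\partial Y_n'$, for most $n$.
\end{proof}

\p{Rows and columns.} Next we show that $\Omega_w$ is never small. Let $Z_1,Z_2$ be the sides of $v$. In case (W) let $F_i$ consist of one pseudo-Anosov element of $\Mod(Z_i)$. In case (S) let $F_i\subset N_{Z_i}$ be a pair of independent pseudo-Anosov maps of $Z_i$ that generate a free group. Let $B_i(L)$ be the ball of radius $L$ in $E_i=\langle F_i\rangle$. The groups $E_1$ and $E_2$ commute and fix each curve of $v$.

Fix a compact connected set $A\subset\EL$, with more than one point, that meets $xA$ for each $x\in F_1\cup F_2$. For $a\in B_1(L)$ the \emph{row} of $a$ is the union of the sets $abA$ over $b\in B_2(L)$. \emph{Columns} are defined by exchanging the sides. Rows and columns are connected, and every row meets every column.

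\begin{lemma}\label{lem:cross}
There is an $L$ so that, for every wall $w$, the set $\Omega_w$ contains a row and a column.
\end{lemma}

\begin{proof}
By symmetry it suffices to find a row. We work with one index $n$ at a time and write $\gamma,Y,f$ for $\gamma_n,Y_n,f_{\gamma_n}$. The row that we find may depend on $n$, but there are finitely many rows and the ultrafilter selects one. Let $c$ be a curve of $\gamma v$ that cuts $Y$.

\emph{Step 1: test domains.} In case (W) a \emph{test domain} is any witness $U$ of $X$ in $\gamma Z_1$. In case (S) it is a component $U$ of the support of $\gamma(E_1)$ on which this group is non-abelian, and which has $c$ in its boundary.

Such a component exists. The commutator subgroup of $\gamma(E_1)$ is supported on the components where $\gamma(E_1)$ is non-abelian. If $c$ bounded none of them, their complement would have a component $Z^+$ containing $\gamma Z_2$ in which $c$ is non-peripheral. Then $N_{Z^+}$ would centralize this commutator subgroup. But by (P2) its centralizer is the smaller group $N_{\gamma Z_2}$.

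In both cases $c\subseteq\partial U$. So either $U$ overlaps $Y$ or $U$ is nested in $Y$. The second possibility occurs only in case (S), since $Y\in\U$.

We claim that the points of $G$ that $f$ takes close to $Q_U$ in $\widehat X$ are close to $v$ in $\C(S)$. In case (W) this holds because $Q_U$ is close to $Q_{\gamma v}$. In case (S), (P3) gives a nontrivial $x\in N_U$. It barely moves the points of $Q_U$, so by \eqref{eq:equiv} the element $\gamma^{-1}(x)\in N_{Z_1}$ barely moves the points in question. The claim follows from (P4).

\emph{Step 2: projecting laminations.} Suppose $p$ and $p'$ have large Gromov product at $v$ in $\C(S)$. Then a geodesic of $\widehat X$ between them stays far from $v$ in $\C(S)$. By Step 1 and (C2), $d_U(f(p),f(p'))$ is bounded. So for $\lambda\in\EL$ we may set $h_U(\lambda)=\pi_Uf(p)$, for any $p$ whose Gromov product with $\lambda$ at $v$ exceeds a uniform constant. By compactness, a fixed finite set of points $p_i$ serves for all $\lambda\in A$. The points $abp_i$ then serve for $abA$.

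We claim that for every $M$ there is an $L$, independent of $\gamma$, with the following property. There are a test domain $U$ and an $a\in B_1(L)$ so that the $h_U$-images of
\[
\bigcup_{b\in E_2}bA\qquad\text{and}\qquad\bigcup_{b\in E_2}abA
\]
are at distance at least $M$ from each other.

In case (W) the map $\pi_Uf$ is coarsely Lipschitz on $X$, so $h_U(abA)$ is close to $\pi_Uf(abo)$. This is close to $\pi_Uf(ao)$, because $f$ is a product map on $Q_v$. Let $a$ be a fixed large power of the generator of $E_1$. Then $f(o)$ and $f(ao)$ are far apart in $X_{\gamma Z_1}$, and (C4) provides $U$.

In case (S) the set $h_U(A)$ has bounded diameter, since $A$ is connected and is covered by a fixed number of neighborhoods on which $h_U$ is coarsely constant. By \eqref{eq:equiv}, Step 1, and (C2), the set $h_U(abA)$ is close to $\gamma(ab)h_U(A)$. The element $\gamma(b)$ acts trivially on $\C(U)$. By a theorem of Mangahas \cite{mangahas}, some word in $\gamma(F_1)$ of length bounded in terms of $S$ is pseudo-Anosov on $U$. Its translation length on $\C(U)$ is uniformly bounded below \cite{mm}. A fixed large power of this word gives $a$. The claim is proved.

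\emph{Step 3: $U$ overlaps $Y$.} Take $M$ large. For the row of $1$ or the row of $a$, every point $\lambda$ has $h_U(\lambda)$ far from $\pi_U(\partial Y)$. Let $p$ be very near such a $\lambda$. Then $f(p)$ is far from $Q_U$, by Step 1. If it were within $R_1+1$ of $Q_Y$, then (C2) would put $\pi_Uf(p)$ close to $\pi_U(\partial Y)$. So $\lambda\notin\Lambda_w$. By (C3) the point $\pi_Yf(p)$ is close to $\pi_Y(\partial U)$, and hence to $\pi_Y(\gamma v)$. So $\lambda\in\Omega_w$.

\emph{Step 4: $U$ is nested in $Y$.} Now the element $x\in N_U$ of Step 1 lies in $\Mod(Y)$, so it barely moves the points of $Q_Y$. As in Step 1, the set $\{\delta_w\leq R_1\}$ is close to $v$ in $\C(S)$. So $\Lambda_w$ is empty, and all of $\EL$ lies in one sector. Take $p$ very near a point of $A$ and $p'$ very near a point of $aA$. Then $d_U(f(p),f(p'))$ is large, so by (C3) a geodesic from $\pi_Yf(p)$ to $\pi_Yf(p')$ passes close to $\pi_Y(\gamma v)$. The length of this geodesic is bounded in $n$. So the one sector is that of $v$, and $\Omega_w=\EL$.
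\end{proof}

\p{Finishing the proof.} We now iterate Lemma~\ref{lem:child}.

\begin{proof}[Proof of Theorem~\ref{thm:reducible}]
Suppose that $\gamma^{-1}(\Stab_N(c))$ is irreducible. Then it contains a pseudo-Anosov element $x$. Choose $v\in V$ so that $\gamma v$ crosses $c$. The constant sequence given by $\gamma$ and the annulus about $c$ is a wall $w_0$. By \eqref{eq:equiv} the function $\delta_{w_0}$ is bounded on the orbit $\langle x\rangle o$. So $\Lambda_{w_0}$ contains both fixed points of $x$.

Define $w_{j+1}=w_j'$ by Lemma~\ref{lem:child}, and write $\Lambda_j=\Lambda_{w_j}$. Let $D_j$ be the component of $\EL\setminus\Lambda_j$ that contains the row and the column given by Lemma~\ref{lem:cross}. Then $D_j\subseteq\Omega_{w_j}$. So $D_{j+1}$ is disjoint from $\Lambda_j$. It meets $D_j$, since rows meet columns, and therefore $D_{j+1}\subseteq D_j$. Each $D_j$ contains one of the finitely many sets $abA$. So the intersection $D$ of the $D_j$ contains one of them, and has more than one point.

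Let $\alpha\colon[0,1]\to\EL$ be a path from a point of $D$ to a point of $\Lambda_0$. It must leave each $D_j$, so there is a first time $t_j$ at which it meets $\Lambda_j$. Before time $t_{j+1}$ the path lies in $D_{j+1}$, which misses $\Lambda_j$. So $t_{j+1}\leq t_j$, and the points $\alpha(t_j)\in\Lambda_j$ converge to some $\lambda$.

By Gabai's theorem there is a second path from $D$ to $\Lambda_0$ that avoids $\lambda$. It gives points of $\Lambda_j$ converging to some $\lambda'\neq\lambda$. So we can choose $p_j,p_j'\in G$, with $\delta_{w_j}\leq R_1$ at both, so that $p_j\to\lambda$ and $p_j'\to\lambda'$.

Consider a geodesic quadrilateral in $\widehat X$ with vertices $p_j,p_j',p_{j+1}',p_{j+1}$. By (C2), as $j\to\infty$ the sides $[p_j,p_{j+1}]$ and $[p_j',p_{j+1}']$ leave every bounded subset of $\C(S)$. The other two sides shadow longer and longer parts of a quasigeodesic of $\C(S)$ from $\lambda$ to $\lambda'$. Since $\widehat X$ is hyperbolic, these two sides are uniformly close in $\widehat X$ along a stretch whose diameter in $\C(S)$ tends to infinity. By ($*$), both $\delta_{w_j}$ and $\delta_{w_{j+1}}$ are uniformly bounded on this stretch. This contradicts Lemma~\ref{lem:child}(2).
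\end{proof}

\section{Proofs of the main theorems}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{main:ended}]
We first reduce to the case $N\leq G_0$. Let $N_*$ be the intersection of the groups $\gamma(N\cap G_0)$ over $\gamma\in\Aut N$. It is characteristic in $N$, and hence normal in $G$. A finitely generated subgroup of $N$ has finitely many subgroups of each index, so it meets $N_*$ in a subgroup of finite index. Thus $N_*$ is locally one-ended. Suppose $\gamma\in\Aut N$ restricts on $N_*$ to conjugation by $\phi\in\MCG(S)$. For $x\in N$ the elements $\gamma(x)$ and $\phi x\phi^{-1}$ act in the same way on $N_*$, which has trivial centralizer. So they are equal. We may therefore assume that $N\leq G_0$.

Let $\gamma\in\Gamma$. We claim that there is a $\phi\in\MCG(S)$ so that $\pi_Sf_\gamma$ is at bounded distance from $\phi\pi_S$.

If $N$ is purely pseudo-Anosov then $\U_0$ is empty. By Proposition~\ref{prop:qi} the map $f_\gamma$ is a quasi-isometry of $G$. The claim then follows from the quasi-isometric rigidity of $G$ \cite{bkmm,hamenstadt}.

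Otherwise fix a nonseparating curve $c$ and a nontrivial $x\in\Stab_N(c)$. Let $h\in G$. By Theorem~\ref{thm:reducible}, applied to $\gamma^{-1}$, the group $\gamma(\Stab_N(hc))$ fixes a curve $c'$. For each $z\in\Stab_G(c)$, the nontrivial element $\gamma(hzxz^{-1}h^{-1})$ of this group moves $f_\gamma(hz)$ a bounded distance, by \eqref{eq:equiv}. By (P4) the point $\pi_Sf_\gamma(hz)$ is close to $c'$. So $f_\gamma$ takes the cosets of $\Stab_G(c)$ to uniformly bounded subsets of $\C(S)$.

Coning off these cosets gives a graph quasi-isometric to $\C(S)$. Hence $f_\gamma$ induces a coarsely Lipschitz map of $\C(S)$, with coarse inverse induced by $f_{\gamma^{-1}}$. Rafi and Schleimer \cite{rs} proved that every quasi-isometry of $\C(S)$ is at bounded distance from a simplicial automorphism, and by Ivanov's theorem \cite{ivanov} this automorphism is a mapping class $\phi$. The claim is proved.

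Now let $x\in N$. By the claim and \eqref{eq:equiv}, the element $\gamma(x)^{-1}\phi x\phi^{-1}$ of $G_0$ moves every point of $\C(S)$ a bounded distance. By (P4) it is trivial. So $\gamma$ is conjugation by $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $N$ has torsion then it contains the Torelli group, by a theorem of Lanier and Margalit \cite{lm}. So it contains a Dehn twist about a separating curve of genus one, and it is geometric by Corollary~\ref{cor:half}.

Suppose that $N$ is torsion free and not geometric. By Theorem~\ref{main:ended}, some finite $F\subset N$ lies in no finitely generated one-ended subgroup. Enlarge $F$ so that it contains two independent pseudo-Anosov elements. Every finitely generated subgroup of $N$ containing $F$ then has infinitely many ends. By Stallings' theorem it is a nontrivial free product.
\end{proof}

\end{document}
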